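\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbB}{\mathbb B}
\newcommand{\bbU}{\mathbb U}
\newcommand{\bbX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sO}{\mathscr O}
\newcommand{\frg}{\mathfrak g}
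\newcommand{\frn}{\mathfrak n}
\newcommand{\frp}{\mathfrak p}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cind}{c-ind}

\begin{document}

\title{Finiteness Theorems for Locally Analytic Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an admissible locally analytic representation of a $p$-adic reductive group. We define a wave front set for $V$ and show that three conditions are equivalent: the wave front set is nilpotent; $V$ has a resolution by compactly induced representations; the analytic Schneider-Stuhler complex of Agrawal and Strauch resolves $V$ at all large levels. We deduce analogues of the theorems of Howe and of Bernstein-Borel-Matsumoto. Such a $V$ has finite length, and all its subquotients are resolved by their Schneider-Stuhler complexes, at a common level. Moreover, the Ext groups between $V$ and any admissible representation, in either order, are finite-dimensional. These representations form a Serre subcategory which is stable under parabolic induction. It contains the Orlik-Strauch representations and the representations of the $p$-adic Langlands correspondence for $\GL_2(\Qp)$.
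\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We determine which admissible locally analytic representations of a $p$-adic reductive group $G$ can be resolved on the Bruhat-Tits building, and we prove that they obey the basic finiteness theorems of smooth representation theory. There is no restriction on $G$ or on $p$.

\vskip8pt

{\it The smooth theory.} By a theorem of Howe, a finitely generated admissible smooth representation has finite length \cite[4.1]{BZ}. By the Bernstein-Borel-Matsumoto theorem, the property of being generated by the vectors fixed by a suitable compact open subgroup passes to subrepresentations \cite{Be}. Schneider and Stuhler \cite{SS} used the latter fact to resolve a finitely generated representation by the chain complex of the building with coefficients in the invariants of certain groups $U_\sigma^{(e)}$. Here $\sigma$ is a facet and $e$ is a large integer, the level.

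\vskip8pt

{\it The locally analytic theory.} Agrawal and Strauch \cite{AS} replace invariant vectors by analytic vectors, and obtain a complex $\cS^{(e)}_\bullet(V)\to V$ for every locally analytic representation $V$. Their results on Ext groups assume that this complex is a resolution. They ask when this is so, and whether there is a Bernstein-Borel-Matsumoto theorem. They prove exactness for a universal representation, and Lahiri \cite{La} had proved it, for a variant of the complex, for principal series of $\GL_2$.

Other resolutions by compactly induced representations are known for principal series \cite{KS,SW} and for the coherent cohomology of Drinfeld spaces \cite{LSW}. Li, Su and Wu \cite{LSW} introduce representations {\it of compact presentation}, which have a finite resolution of this kind together with a way of varying it. They show that $\Ext^i_G(V,W)$ is finite-dimensional if $V$ is of compact presentation and $W$ is admissible. All these resolutions come from a concrete model of $V$, and they do not pass to its subquotients. Finite length has likewise been established family by family, see for instance \cite{OS,Di}.

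\vskip8pt

{\it The wave front set.} Let $\Lambda$ be a lattice in $\frg=\Lie(G)$, and let $\bbX$ be the variety of characters of $\Lambda$, an open polydisc. The distribution algebra of $\exp(p^n\Lambda)$ is the space of functions on $\bbX$, with a product which tends to the commutative one as $n\to\infty$. Over any given affinoid subdomain $\bbU$, and for $n$ large, we can therefore localize the dual $V'$. The wave front set $\WF(V)\subset\bbX$ is the locus where these localizations fail to vanish for large $n$. We call it {\it nilpotent} if each of its points is trivial on $\Lambda\cap\frp$ for some minimal parabolic subalgebra $\frp$, defined over the ground field. For smooth $V$ this is the kind of condition on $K$-types which Howe considered in \cite{Ho}.

By a {\it compact resolution} we mean a resolution, possibly infinite, by finite sums of representations compactly induced from duals of Banach spaces; see Definition \ref{def-compact}.

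\vskip8pt

{\bf Theorem A {\rm (Theorem \ref{thm-equiv})}.} {\it For an admissible locally analytic representation $V$ of $G$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\cS_\bullet^{(e)}(V)\to V$ is a resolution for all sufficiently large $e$.
\item $V$ has a compact resolution. (This holds if $\cS_\bullet^{(e)}(V)\to V$ is a resolution for one $e$.)
\item $\WF(V)$ is nilpotent.
\end{enumerate}}

\vskip8pt

The point of (c) is that it is local, and visibly inherited by subquotients. This leads to our main result.

\vskip8pt

{\bf Theorem B {\rm (Theorems \ref{thm-exact}, \ref{thm-ext} and \ref{thm-length})}.} {\it Suppose that $V$ satisfies these conditions.
\begin{enumerate}
\item $V$ has finite length.
\item There is an $e_0$ such that $\cS^{(e)}_\bullet(W)\to W$ is a resolution for every subquotient $W$ of $V$ and every $e\ge e_0$. In particular, every closed subrepresentation of $V$ is generated by its analytic vectors of level $e_0$.
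\item For every admissible $W$ and every $i$, the spaces $\Ext^i_G(V,W)$ and $\Ext^i_G(W,V)$ are finite-dimensional.
\end{enumerate}}

\vskip8pt

Statements (1) and (2) are the analogues of the theorems of Howe and of Bernstein-Borel-Matsumoto, with finite generation replaced by the existence of a compact resolution. For smooth representations the two hypotheses agree. Once (a) is known, the assertion about $\Ext^i_G(V,W)$ follows from the Cartan-Serre argument which is also used in \cite{LSW}. What is new in (3) is the class to which it applies, and the statement in the other variable.

\vskip8pt

{\bf Theorem C {\rm (Corollary \ref{cor-serre} and Section \ref{sec-examples})}.} {\it The representations in Theorem A form a Serre subcategory of the admissible representations, and they are preserved by parabolic induction. They include the tensor products of finite-dimensional representations with smooth representations of finite length, all Orlik-Strauch representations, and the locally analytic vectors of every absolutely irreducible admissible unitary Banach space representation of $\GL_2(\Qp)$.}

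\vskip8pt

Thus the exactness hypothesis in \cite{AS} holds for all these representations. For example, the Ext groups between an irreducible constituent of a principal series and any admissible representation are finite-dimensional.

\vskip8pt

{\it Methods and their sources.} The localization uses Gutt's star product \cite{Gu}, transported to $\bbX$. It deforms the multiplication but not the underlying Banach spaces, so that Tate's acyclicity theorem is still available. Flatness is proved with presentations like those in \cite{AW19}. The implication (b)$\Rightarrow$(c) is a vanishing theorem for group homology in which one almost central element does all the work; compare \cite{CK}. For (c)$\Rightarrow$(a) we show that the homology of the complex does not change with the level. Locally on $\bbX$ this comes down to the contractibility of convex subcomplexes of the building, an idea familiar in the smooth theory from \cite{SS,MS,BKV}. Finally, nilpotence makes the Beilinson-Bernstein localization holonomic, and we obtain finite length from the Bernstein inequality of Ardakov and Wadsley \cite{AW13}.

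\vskip8pt

{\it What is left open.} We do not know whether an admissible representation which is merely generated by analytic vectors of some level has nilpotent wave front set. By Theorem A, this is all that remains of the question of exactness in \cite{AS}, for admissible representations and large levels.

\subsection*{Notation}

\begin{para}
Let $E\supset F$ be finite extensions of $\Qp$, and let $\varpi_F$ be a uniformizer of $F$. The coefficient field is $E$, with integers $\cO$, uniformizer $\varpi$, residue field $k_E$, and $|p|=p^{-1}$. Let $G=\mathbf G(F)$ for a connected reductive group $\mathbf G$ over $F$, with semisimple building $\BT$. We regard $\frg=\Lie(G)$ as a Lie algebra over $\Qp$, of dimension $d$, and put $\frg_E=\frg\otimes_\Qp E$. Lattices in $\frg$ are $\Zp$-lattices of rank $d$. The letter $\frp$ always denotes the Lie algebra of a minimal parabolic $F$-subgroup. These $\frp$ form a compact space.
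\end{para}

\begin{para}
{\it Admissible} means admissible locally $\Qp$-analytic \cite{ST03}, and $D(H)$ is the locally $\Qp$-analytic distribution algebra of $H$. Throughout, $V$ is an admissible representation of $G$ and $M=V'$ is its coadmissible dual. Subquotients are formed with closed subspaces. We put $\Ext^i_G(V,W)=\Ext^i_{D(G)}(W',V')$, computed in abstract modules. Admissible locally $F$-analytic representations are a special case, and their analytic vectors are the same from either point of view.
\end{para}

\begin{para}
Put $\kappa=1$ if $p>2$ and $\kappa=2$ if $p=2$. We fix $r\in(\frac1p,1)\cap p^{\mathbb Q}$ and set $s=r^\kappa$. The exponential map is defined, injective and $G$-equivariant on an $\Ad(G)$-stable open neighborhood of $0$ in $\frg$. A lattice $L$ in this neighborhood is {\it small} if $[L,L]\subset p^\kappa L$ and $\exp L$ is a uniform group with Lie lattice $L$. For any lattice $L$, the lattice $p^nL$ is small for $n\gg0$. Intersections of small lattices are small.
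\end{para}

\section{Analytic vectors and Schneider-Stuhler complexes}

\subsection{Analytic vectors}

\begin{para}\label{ML}
Let $L$ be small, let $H=\exp L$, and let $h_1,\dots,h_d$ be the exponentials of a basis of $L$. The Banach algebra $D_r(H)$ consists of the series $\sum a_\alpha(h_1-1)^{\alpha_1}\cdots(h_d-1)^{\alpha_d}$ with $|a_\alpha|s^{|\alpha|}\to0$. It is noetherian and flat over $D(H)$ \cite[\S\S3--4]{ST03}. Put
\[ M(L)=D_r(H)\otimes_{D(H)}M . \]
This is a finitely generated Banach $D_r(H)$-module in which $M$ has dense image, and it is an exact functor of $M$. An inclusion $L_1\subset L_2$ gives a continuous map $M(L_1)\to M(L_2)$, and $g\in G$ gives $M(L)\cong M(\Ad(g)L)$. The dual $M(L)'$ is the space of analytic vectors $\underline{\Hom}_H(D_r(H),V)$ of \cite[\S3.3]{AS}.
\end{para}

\begin{lemma}\label{lem-levels}
The map $M(pL)\to M(L)$ is compact. One has $M=\varprojlim_nM(p^nL)$, and $\varprojlim^1_nM(p^nL)=0$.
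\end{lemma}

\begin{proof}
In $D_r(H)$ we have $\|h_i^p-1\|\le\max(s^p,s/p)<s$. Hence $D_r(H^p)\to D_r(H)$ is compact, and the first claim follows by finite generation. Next, $M(p^nL)=D^{(n)}\otimes_{D(H)}M$ for the Banach algebra $D^{(n)}=D_r(H^{p^n})\otimes_{D(H^{p^n})}D(H)$. By continuity, $D(H)\to D^{(n)}$ factors through some $D_{r'}(H)$. Conversely, $D(H)\to D_{r'}(H)$ factors through $D^{(n)}$ as soon as all $\|h_i^{p^n}-1\|_{r'}\le s$. So the two projective systems are cofinal, and \cite[\S3]{ST03} applies.
\end{proof}

\subsection{Lattices attached to the building}

\begin{para}
For $x\in\BT$ let $\frg_{x,0+}\subset\frg_{x,0}$ be the Moy-Prasad lattices \cite{MP}, \cite[ch.~13]{KP}. For $e\in\Z$ put $L_x^{(e)}=\varpi_F^e\frg_{x,0+}$. These lattices depend only on the facet $\sigma$ containing $x$, and we also index them by facets. For large $e$ all $L^{(e)}_\sigma$ are small, and $U_\sigma^{(e)}=\exp L_\sigma^{(e)}$ are the groups of \cite[\S4.1]{AS}.
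\end{para}

\begin{lemma}\label{lem-convex}
Let $J$ be a lattice. The sets $\{x: L_x^{(e)}\subset J\}$ and $\{x: J\subset\frg_{x,0}\}$ are bounded convex subcomplexes of $\BT$. In particular they are empty or contractible.
\end{lemma}

\begin{proof}
Fix an apartment, with root decomposition $\frg=\mathfrak z\oplus\bigoplus_a\frg_a$. Each $\frg_a$ has a chain of lattices $\frg_\psi$, indexed by the affine roots $\psi$ of gradient $a$. For $x$ in the apartment, $\frg_{x,0+}$ (resp.\ $\frg_{x,0}$) is the sum of a fixed lattice in $\mathfrak z$ and the $\frg_\psi$ with $\psi(x)>0$ (resp.\ $\psi(x)\ge0$). So either set meets the apartment in the empty set or in an intersection of closed half-apartments. Since any two points lie in an apartment, both sets are convex subcomplexes. Choose a vertex $x_0$ and an $R$ with $p^R\frg_{x_0,0}\subset J\subset p^{-R}\frg_{x_0,0}$. In an apartment containing $x_0$ and $x$, either condition then bounds $a(x-x_0)$ for all roots $a$, in terms of $R$ and $e$ only.
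\end{proof}

\subsection{The complexes}

\begin{para}\label{complexes}
Let $\Sigma$ be a locally finite polysimplicial complex. Vector spaces $\cF(\sigma)$ with transitive maps $\cF(\sigma)\to\cF(\tau)$ for $\sigma\subset\overline\tau$ define a sheaf on $\Sigma$. Its cohomology is computed by the cellular complex $C^\bullet(\Sigma,\cF)$, with $C^q=\prod_{\dim\sigma=q}\cF(\sigma)$. For large $e$ we obtain a complex of Fr\'echet spaces
\begin{equation}\label{eq-cochain}
0\to M\to C^\bullet\big(\BT,\ \sigma\mapsto M(L_\sigma^{(e)})\big).
\end{equation}
Its continuous dual is the analytic Schneider-Stuhler complex $\cS^{(e)}_\bullet(V)\to V\to0$, for the coefficient system used in \cite[\S5]{AS}. By the Hahn-Banach and closed range theorems, a complex of Fr\'echet spaces is exact if and only if its dual is exact. So $\cS_\bullet^{(e)}(V)\to V$ is a resolution if and only if \eqref{eq-cochain} is exact. It is then also a resolution by solid vector spaces, because $\Hom^{\rm cont}(-,C(S,E))$ is exact on Fr\'echet spaces for every profinite set $S$.
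\end{para}

\begin{definition}\label{def-compact}
Let $H\subset G$ be an open subgroup which is compact modulo the center. Let $N$ be a Banach space with an action $H\to\GL(N)$ which is continuous for the operator norm. Put $I_H^G(N)=\prod_{g\in G/H}gN$; its dual is $\cind_H^GN'$. A {\it compact resolution} of $V$ is the dual of an exact sequence
\[0\to M\to C^0\to C^1\to\cdots\]
of Fr\'echet representations in which each $C^q$ is a finite product of representations $I_H^G(N)$.
\end{definition}

If \eqref{eq-cochain} is exact, it gives a compact resolution, with $H$ running through stabilizers of facets.

\section{Microlocalization}

\subsection{Quantizing the character variety}

\begin{para}
Fix a lattice $\Lambda$ with basis $X_1,\dots,X_d$, and put $K_n=\exp(p^n\Lambda)$ for $n\gg0$. Let $\bbX=\bbX_\Lambda$ be the Berkovich space over $E$ of continuous characters of the additive group $\Lambda$. For $X\in\Lambda$ let $\delta_X$ be the function $\chi\mapsto\chi(X)$. Then $\bbX$ is the open unit polydisc with coordinates $b_i=\delta_{X_i}-1$, and $\sO(\bbX)=D(\Lambda)$ by Amice's theorem. The map $X\mapsto\ell_X=\log\delta_X$ extends $E$-linearly to $\frg_E$. Let $\partial_i$ be the derivation with $\partial_i\delta_X=x_i\delta_X$ for $X=\sum x_iX_i$. For a subgroup $J\subset\Lambda$ put $\|\chi\|_J=\sup_{X\in J}|\chi(X)-1|$.

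A {\it polydisc} is a set $\{\|\chi\|_\Lambda\le s'\}$ with $s'\in(0,1)\cap p^{\mathbb Q}$. A {\it Laurent domain} is a subset of a polydisc defined by finitely many conditions $|f|\le1$ or $|f|\ge1$, with $f\in\sO(\bbX)$. Laurent domains are stable under finite intersections, and contain a basis of neighborhoods of every point. We give $\sO(\bbU)$ the supremum norm. In the phrase ``for $n\gg0$'' the bound may depend on the finitely many domains and functions under discussion.
\end{para}

\begin{para}{\it The star product.}
Let $X+Y+\sum_{m\ge2}u_m(X,Y)$ be the Baker-Campbell-Hausdorff series, with $u_m$ homogeneous of degree $m$. For $X=\sum x_iX_i$ and $Y=\sum y_iX_i$ write
\[\exp\Big(\sum_{m\ge2}\hbar^{m-1}\ell_{u_m(X,Y)}\Big)=\sum_{j\ge0}\hbar^jB_j(\ell,x,y),\qquad \ell=(\ell_{X_1},\dots,\ell_{X_d}).\]
Then $B_0=1$, and $B_j$ is a polynomial of degree at most $3j$. Its coefficients are bounded by $C^j$ for a constant $C$, because the $p$-adic denominators of $u_m$ and of $1/m!$ grow at most exponentially. Define $B_j(f,g)$ by replacing each monomial $\ell^\gamma x^\alpha y^\beta$ by $\ell^\gamma\cdot\partial^\alpha f\cdot\partial^\beta g$, and set
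\[f*g=f*_ng=\sum_{j\ge0}p^{nj}B_j(f,g).\]
\end{para}

\begin{proposition}\label{prop-star}
Let $\bbU$ be a Laurent domain and $n\gg0$.
\begin{enumerate}
\item The product $*$ makes $\sO(\bbU)$ a Banach algebra $\cA_n(\bbU)$. One has $\|f*g-fg\|\le\varepsilon_n\|f\|\|g\|$ with $\varepsilon_n\to0$. The unit ball $\cA_n(\bbU)^\circ$ is noetherian.
\item There is a continuous homomorphism $D(K_n)\to\cA_n(\bbU)$ with $\exp(p^nX)\mapsto\delta_X$.
\item If $\bbU$ is the polydisc of radius $s'$, the products $b_1^{*\alpha_1}*\cdots*b_d^{*\alpha_d}$ form an orthogonal basis, with norms $s'^{|\alpha|}$. Hence $\cA_n(\bbU)=D_{r'}(K_n)$ if $s'=r'^\kappa$ with $r'>1/p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $\ell_{X_i}$ and $\partial_i$ are bounded operators on $\sO(\bbU)$. So $\|B_j(f,g)\|\le C_\bbU^j\|f\|\|g\|$, which gives convergence and the estimate. Put $X\circ Y=p^{-n}\log(\exp(p^nX)\exp(p^nY))$ and $Z=X\circ Y-X-Y$. For $n\gg0$ we have $\exp(\ell_Z)=\delta_Z$ on $\bbU$ for all $X,Y\in\Lambda$, and hence
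\[\delta_X*\delta_Y=\delta_{X\circ Y}.\]
The $\delta_X$ span a dense subspace of the functions on a polydisc. So $*_n$ is associative on a polydisc containing $\bbU$, for all large $n$. Comparing coefficients of powers of $p^n$, we obtain identities between tridifferential operators. These persist on $\bbU$ and give associativity there. Once $\varepsilon_n\le|\varpi|$, the ring $\cA_n(\bbU)^\circ/\varpi$ is the commutative ring $\sO(\bbU)^\circ/\varpi$, which is finitely generated over $k_E$ \cite[6.4.1]{BGR}. By completeness $\cA_n(\bbU)^\circ$ is noetherian.

For (2), the chart $X\mapsto\exp(p^nX)$ identifies $D(K_n)$ with $\sO(\bbX)$ as a Fr\'echet space. Restriction to $\bbU$ is multiplicative on Dirac distributions, hence everywhere. For (3), induction shows that the displayed product differs from $b^\alpha$ by an element of norm at most $\varepsilon_ns'^{|\alpha|}$.
\end{proof}

\begin{para}\label{functoriality}{\it Functoriality.}
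Identities between polydifferential operators can be tested on the $\delta_X$. Therefore $*$ is compatible with restriction to subdomains, and with pullback along the map $\bbX_\Lambda\to\bbX_{\Lambda_1}$ induced by a Lie algebra homomorphism $\frg_1\to\frg$ which sends $\Lambda_1$ into $\Lambda$. For the same reason the inversion $\chi\mapsto\chi^{-1}$ gives anti-isomorphisms $\cA_n(\bbU)\to\cA_n(\bbU^{-1})$, compatible with inversion on $K_n$.
\end{para}

\subsection{Flatness}

\begin{proposition}\label{prop-flat}
Let $\bbU'\subset\bbU$ be Laurent domains. For $n\gg0$, the algebra $\cA_n(\bbU')$ is left and right flat over $\cA_n(\bbU)$ and over $D(K_n)$.
\end{proposition}

\begin{proof}
Flatness over $D(K_n)$ follows from the first claim and \ref{prop-star}(3). By \ref{functoriality} we need only consider right modules. We may assume that $\bbU'$ is cut out in $\bbU$ by one condition, (i) $|f|\le1$ or (ii) $|f|\ge1$. Put $A=\cA_n(\bbU)$ and $A'=\cA_n(\bbU')$. Let $A\langle t\rangle$ be the right $A$-module of series $\sum t^ja_j$ with $a_j\to0$, and let $f$ act on the coefficients by left $*$-multiplication. Consider the complex of right $A$-modules
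\begin{equation}\label{eq-pres}
0\to A\langle t\rangle\xrightarrow{\ \phi\ }A\langle t\rangle\xrightarrow{\ \psi\ }A'\to0,\qquad \psi\Big(\sum t^ja_j\Big)=\sum g^{*j}*a_j .
\end{equation}
In case (i), $\phi=t-f$ and $g=f$. In case (ii), $\phi=1-tf$ and $g$ is the $*$-inverse of $f$ in $A'$. This inverse exists for $n\gg0$ and tends to $1/f$. In both cases $\|g\|_{\bbU'}\le1$.

The Banach spaces in \eqref{eq-pres} do not depend on $n$. As $n\to\infty$, the maps converge in operator norm to those of the usual exact sequence presenting $\sO(\bbU')$. That sequence has a bounded contracting homotopy $\eta$. If $\partial$ denotes the differential of \eqref{eq-pres}, then $\partial\eta+\eta\partial$ is invertible for $n\gg0$. So \eqref{eq-pres} is exact.

For a finitely generated $A$-module $N$ we have $A\langle t\rangle\otimes_AN=N\langle t\rangle$, which is an exact functor of $N$. Hence $\Tor_1^A(A',N)$ is the kernel of $\phi$ on $N\langle t\rangle$. In case (ii) this is clearly zero. In case (i) let $\sum t^jm_j$ be in the kernel, so that $fm_0=0$ and $fm_{j+1}=m_j$. The $A^\circ$-module $S$ generated by the $m_j$ is bounded, hence finitely generated. For $n\gg0$ we have $[f,A^\circ]\subset\varpi A^\circ$. Thus $f$ preserves $S$ and acts $A^\circ$-linearly on $S/\varpi S$. This action is surjective. It is also nilpotent, since finitely many $m_j$ generate $S$. Therefore $S=\varpi S$, and $S=0$ by Nakayama's lemma.
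\end{proof}

\begin{para}\label{Mn}
For $n\gg0$ define
\[\cM_n(\bbU)=\cA_n(\bbU)\otimes_{D(K_n)}M .\]
It is a finitely generated Banach $\cA_n(\bbU)$-module, and $M\to\cM_n(\bbU)$ is continuous. The following statements hold for $n$ beyond a bound which does not depend on $M$.
\begin{enumerate}
\item $\cM_n(\bbU)$ is an exact functor of $M$. If it vanishes, so does $\cM_n(\bbU')$ for a given $\bbU'\subset\bbU$.
\item Take a bounded exact complex whose terms are finite sums of spaces $\sO(\bbU')$ with $\bbU'\subset\bbU$, and whose differentials are signed sums of restriction maps. It remains exact if $\sO$ is replaced by $\cM_n$. Indeed, it is a bounded exact complex of flat right $\cA_n(\bbU)$-modules. By Tate's theorem this applies to the alternating \v Cech complex of a finite covering of $\bbU$ by Laurent domains.
\item If $\cM_n$ vanishes on $\bbU\cap\{|f|\ge1\}$, then $f^{*j}m\to0$ for all $m\in\cM_n(\bbU)$. Indeed, by \eqref{eq-pres} the operator $1-tf$ is then surjective on $\cM_n(\bbU)\langle t\rangle$.
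\end{enumerate}
For a lattice $L\subset\Lambda$ let $\bbB_L$ be the Laurent domain $\{\|\chi\|_L\le s\}$. Note that $\bbB_{L_1+L_2}=\bbB_{L_1}\cap\bbB_{L_2}$.
\end{para}

\begin{lemma}\label{lem-BL}
For $n\gg0$ one has $\cM_n(\bbB_L)=M(p^nL)$, compatibly with inclusions of lattices.
\end{lemma}

\begin{proof}
The domain $\bbB_L$ is the preimage of the polydisc $\bbB\subset\bbX_L$ of radius $s$. Hence $\sO(\bbB_L)=\bigoplus\sO(\bbB)\delta_X$, where $X$ runs through representatives of $\Lambda/L$. For $n\gg0$ the map $(a_X)\mapsto\sum a_X*\delta_X$ is a small perturbation of this isomorphism, hence an isomorphism. Moreover, the elements $\exp(p^nX)$ then represent the cosets of $H=\exp(p^nL)$ in $K_n$. By \ref{prop-star}(3) we obtain $\cA_n(\bbB_L)=D_r(H)\otimes_{D(H)}D(K_n)$, and the formula follows. Compatibility can be checked on the dense image of $M$.
\end{proof}

\subsection{The wave front set}

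\begin{definition}
The {\it wave front set} $\WF(V)\subset\bbX$ is the complement of the set of points which have a Laurent neighborhood $\bbU$ with $\cM_n(\bbU)=0$ for all $n\gg0$. We say that $\WF(V)$ is {\it nilpotent} if it is contained in
\[\cN=\{\chi\in\bbX:\ \chi\text{ is trivial on }\Lambda\cap\frp\text{ for some }\frp\}.\]
\end{definition}

\begin{para}\label{WF-formal}
If a Laurent domain $\bbU$ does not meet $\WF(V)$, then $\cM_n(\bbU)=0$ for $n\gg0$, by compactness and \ref{Mn}(2). If $V_1\subset V$ is a closed subrepresentation, then $\WF(V)=\WF(V_1)\cup\WF(V/V_1)$, by \ref{Mn}(1). Replacing $\Lambda$ by $p^{-a}\Lambda$ only shifts the index $n$, so it does not affect nilpotence. We will see in Theorem \ref{thm-equiv} that nilpotence does not depend on $\Lambda$ at all.
\end{para}

\begin{lemma}\label{lem-nbhd}
Every $\chi\notin\cN$ has a Laurent neighborhood $\bbU$ with the following property. There is an integer $c_0$ such that, for every $\frp$, some $X\in\Lambda\cap\frp$ satisfies $|\delta_X-1|\ge p^{-c_0}$ on $\bbU$. In particular, $\cN$ is closed.
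\end{lemma}

\begin{proof}
Given $\frp$, choose $X\in\Lambda\cap\frp$ with $\chi(X)\ne1$, and a Laurent neighborhood of $\chi$ on which $|\delta_X-1|$ is bounded below. The same bound holds there for all $X'$ close to $X$, and every $\frp'$ close to $\frp$ contains such an $X'$. Now use the compactness of the space of all $\frp$.
\end{proof}

\section{Compact resolutions and nilpotence}

\subsection{A vanishing theorem}

\begin{para}
For a compact open subgroup $\Gamma\subset G$ and a $\Zp[[\Gamma]]$-module $T$ put $H_i(\Gamma,T)=\Tor_i^{\Zp[[\Gamma]]}(\Zp,T)$. As $\Zp[[\Gamma]]$ is noetherian, these functors commute with products. If $\Gamma$ is uniform, they vanish for $i>d$, and $\dim H_i(\Gamma,\mathbb F_p)=\binom di$ \cite[V.2.2]{Lz}. We let $h\in K_n$ act on $\cA_n(\bbU)$ by right multiplication with $h^{-1}$.
\end{para}

\begin{proposition}\label{prop-vanishing}
Let $\bbU$ and $c_0$ be as in Lemma \ref{lem-nbhd}, and put $c=2c_0(d+1)$. Let $H\subset G$ be compact open, let $k\ge1$, and let $W$ be an $\cO/p^k$-module on which $H$ acts through a finite discrete quotient. For $n\gg0$, the groups
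\[H_i\big(K_n\cap gHg^{-1},\ \cA_n(\bbU)^\circ\otimes_\cO gW\big)\]
are killed by $p^c$ for all $i$ and all $g\in G$.
\end{proposition}

\begin{proof}
All lower bounds on $n$ below are independent of $g$. Choose $m$ with $\|\delta_{p^mY}-1\|_\bbU\le p^{-k}$ for all $Y\in\Lambda$. Then $K_{n+m}$ acts trivially on $\cA_n(\bbU)^\circ/p^k$. Choose a small $\Ad(H)$-stable lattice $\Lambda'$ such that $K'=\exp\Lambda'$ lies in $H$ and acts trivially on $W$. Put
\[\Gamma=K_n\cap gHg^{-1},\qquad\Gamma'=K_{n+m}\cap gK'g^{-1},\qquad T=\cA_n(\bbU)^\circ\otimes gW .\]
Then $\Gamma'$ is uniform and normal in $\Gamma$, and $T$ is a module over $R=(\Z/p^k)[\Gamma/\Gamma']$.

\vskip4pt
{\it Step 1. An almost central element.} Write the Cartan decomposition as $G=\Omega A^+\Omega$, with $\Omega$ compact and with the operators $\Ad(a^{-1})$, $a\in A^+$, uniformly bounded on a fixed $\frp_0$. For $g=\omega_1a\omega_2$ take $\frp=\Ad(\omega_1)\frp_0$. Then
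\[p^b(\Lambda\cap\frp)\subset\Ad(g)\Lambda'\]
for an integer $b$ independent of $g$. We may assume that $p^b\Lambda$ is small. Take $X\in\Lambda\cap\frp$ as in Lemma \ref{lem-nbhd}, and put $h_0=\exp(p^bX)$ and $h=\exp(p^nX)=h_0^{p^{n-b}}$. Then $h_0\in K_b\cap gK'g^{-1}$ normalizes $\Gamma'$, and $h\in\Gamma$ acts trivially on $gW$.

For $n\ge m+b$ we have $[h,K_n]\subset K_{n+m}$. Also $[h,gHg^{-1}]\subset gK'g^{-1}$. So $h$ is central in $\Gamma/\Gamma'$. Furthermore, $h_0$ acts by an automorphism of $p$-power order on $H_j(\Gamma',\Z/p^k)$, a group with at most $p^{k2^d}$ elements. Hence $h$ acts trivially on these groups for $n\gg0$.

\vskip4pt
{\it Step 2. A power of $h-1$ kills the homology.} Let $P_\bullet\to\Zp$ be a resolution by finitely generated free right $\Zp[[\Gamma]]$-modules, and put $\overline P=P_\bullet\otimes_{\Zp[[\Gamma]]}R$. Its homology is $H_*(\Gamma',\Z/p^k)$, which lies in degrees $0,\dots,d$. The central element $h-1$ of $R$ acts as zero on this homology. Therefore $(h-1)^{d+1}$ is zero on $\overline P$ in the derived category, hence null-homotopic. So the endomorphism $h-1$ of the complex $\overline P\otimes_RT$ induces an endomorphism of $H_*(\Gamma,T)$ whose $(d+1)$-st power is zero.

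\vskip4pt
{\it Step 3. The element $h-1$ is almost invertible.} By \ref{prop-star}(1), for $n\gg0$ the function $\delta_{-X}-1$ has a $*$-inverse of norm at most $p^{c_0}$. Hence the kernel and cokernel of $h-1$ on $T$, and on $\overline P\otimes_RT$, are killed by $p^{c_0}$. The cokernel of $h-1$ on $H_*(\Gamma,T)$ is then killed by $p^{2c_0}$. Together with Step 2 this proves the claim.
\end{proof}

\begin{para}\label{shifting}
We will use the proposition together with two remarks. First, an open subgroup $H$ which is compact modulo the center has a unique maximal compact subgroup, and may be replaced by it in $K_n\cap gHg^{-1}$. Second, let $0\to T\to T^0\to T^1\to\cdots$ be an exact sequence of $\Zp[[K_n]]$-modules. If $H_*(K_n,T^q)$ vanishes (resp.\ is killed by $p^c$) for $q\le d$, then $H_0(K_n,T)$ vanishes (resp.\ is killed by $p^{c(d+1)}$). This follows by dimension shifting, since $H_{d+1}(K_n,-)=0$.
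\end{para}

\subsection{Consequences}

\begin{theorem}\label{thm-nilp}
If $V$ has a compact resolution, then $\WF(V)$ is nilpotent.
\end{theorem}

\begin{proof}
Let $\bbU$ be as in Lemma \ref{lem-nbhd}, and put $A=\cA_n(\bbU)$. We must show that $\cM_n(\bbU)=0$ for $n\gg0$. Consider $(H,N)$ as in Definition \ref{def-compact}. Choose a unit ball $N^\circ$ stable under the maximal compact subgroup of $H$, and apply Proposition \ref{prop-vanishing} to $W=N^\circ/p^{c+1}$.

Put $\Gamma=K_n\cap gHg^{-1}$. The complex $P_\bullet\otimes(A^\circ\hot gN^\circ)$ is $p$-adically complete and torsion-free, and the homology of its reduction modulo $p^{c+1}$ is killed by $p^c$. So for each cycle $z$ we have $p^cz=\partial y_0+p^{c+1}z_1$ with a cycle $z_1$. Iterating, we get $p^cz=\partial(y_0+py_1+\cdots)$. Thus $H_*(\Gamma,A\hot gN)=0$ for all $g$. By Shapiro's lemma,
\[H_*\big(K_n,A\hot I_H^G(N)\big)=\prod_{g\in K_n\backslash G/H}H_*\big(K_n\cap gHg^{-1},A\hot gN\big)=0 .\]
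The functor $A\hot-$ is exact on Fr\'echet spaces, and only finitely many pairs $(H,N)$ occur in $C^0,\dots,C^d$. So $H_0(K_n,A\hot M)=0$ for $n\gg0$, by \ref{shifting}. The natural surjection $A\hot M\to\cM_n(\bbU)$ factors through this space.
\end{proof}

\begin{theorem}\label{thm-banach}
Let $\Pi$ be an admissible unitary Banach space representation of $G$, with invariant unit ball $\Pi^\circ$. Suppose that each $\Pi^\circ/p^k$ has a resolution by finite sums of representations $\cind_H^GW$, where $H$ is open and compact modulo the center, and $W$ is a finite smooth $(\cO/p^k)[H]$-module. Then the space $V$ of locally analytic vectors in $\Pi$ has nilpotent wave front set.
\end{theorem}

\begin{proof}
Let $\bbU$, $c$ and $A$ be as before, and fix $k>c(d+1)$. Put $\pi=\Pi^\circ/p^k$ and $T=A^\circ/p^k$. By \cite[7.1]{ST03} we have $\cM_n(\bbU)=Y[1/p]$, where
\[Y=A^\circ\otimes_{\cO[[K_n]]}\Hom_\cO(\Pi^\circ,\cO)\]
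is finitely generated over $A^\circ$. The module $T$ is free, hence injective, over $\cO/p^k$. So $\Hom_\cO(-,T)$ is exact on $\cO/p^k$-modules. It takes $\cind_H^GW$ to $\prod_{g\in G/H}T\otimes gW^\vee$. By Proposition \ref{prop-vanishing} and \ref{shifting}, the group $H_0(K_n,\Hom_\cO(\pi,T))$ is killed by $p^{c(d+1)}$ for $n\gg0$.

Let $\pi_0\subset\pi$ be the finite module of invariants under an open normal subgroup of $K_n$ which acts trivially on $T$. Then $Y/p^kY=H_0(K_n,\Hom_\cO(\pi_0,T))$, and this is a quotient of the previous group. Hence $p^{c(d+1)}Y\subset p^kY$. Nakayama's lemma gives $Y[1/p]=0$.
\end{proof}

\section{Exactness of the Schneider-Stuhler complex}

\subsection{A local statement}

\begin{lemma}\label{lem-local}
Assume that $\WF(V)$ is nilpotent. Fix $j\in\Z$ and write $L_\tau=L_\tau^{(j)}$. Let $J$ be a lattice and $\Sigma\subset\BT$ a finite convex subcomplex. Suppose that for every $\frp$ there is a facet $\tau$ of $\Sigma$ with $L_\tau\subset pJ+\frp$. Then
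\[M(p^nJ)\longrightarrow C^\bullet\big(\Sigma,\ \tau\mapsto M(p^n(J+L_\tau))\big)\]
is a quasi-isomorphism for $n\gg0$. The same bound on $n$ works for all subquotients of $V$.
\end{lemma}

\begin{proof}
After rescaling $\Lambda$ we may assume that it contains $J$ and the $L_\tau$ for $\tau$ in $\Sigma$. Put $\bbB_\tau=\bbB_J\cap\bbB_{L_\tau}$. By Lemma \ref{lem-BL} the map in question is $\cM_n(\bbB_J)\to C^\bullet(\Sigma,\cM_n(\bbB_\tau))$.

Let $\chi\in\bbB_J$ be trivial on $\Lambda\cap\frp$, and choose $\tau$ with $L_\tau\subset pJ+\frp$. Then $L_\tau\subset pJ+(\Lambda\cap\frp)$, and therefore
\[\|\chi\|_{L_\tau}\le\|\chi\|_{pJ}\le\max(s^p,s/p)<s .\]
So $\bbB_\tau$ is a neighborhood of $\chi$ in $\bbB_J$. Since $\cN$ is closed and $\bbB_J$ is compact, $\bbB_J$ is covered by the $\bbB_\tau$ together with finitely many Laurent domains $\bbU_i\subset\bbB_J$ disjoint from $\cN$. For $n\gg0$ we have $\cM_n(\bbU_i)=0$ for all $i$. This is the only place where the bound on $n$ depends on $V$, and the vanishing passes to subquotients.

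Apply \ref{Mn}(2) to this covering of $\bbB_J$ and to the induced coverings of the $\bbB_\tau$. We are reduced to showing that
\[\cM_n(\bbU)\to C^\bullet\big(\Sigma,\cM_n(\bbU\cap\bbB_\tau)\big)\]
is a quasi-isomorphism whenever $\bbU$ is an intersection of members of the covering. If $\bbU$ lies in some $\bbU_i$, all terms vanish. Otherwise $\bbU$ lies in some $\bbB_{\tau_0}$. By \ref{Mn}(2) it is then enough to prove the statement with $\sO$ in place of $\cM_n$.

For this we regard $\bbU$ as an adic space, so that the $\bbU\cap\bbB_\tau$ are open. Given a point $\chi\in\bbU$, let $J_\chi$ be the sum of the $L_\tau$ with $\tau$ in $\Sigma$ and $\chi\in\bbB_\tau$. Then $\chi\in\bbB_{J_\chi}$, so $\chi\in\bbB_\tau$ if and only if $L_\tau\subset J_\chi$. By Lemma \ref{lem-convex} these $\tau$ form a convex subcomplex of $\Sigma$. It contains $\tau_0$, so it is contractible. Hence the augmented cellular chain complex
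\[\cdots\to\bigoplus_{\dim\tau=1}\Z_{\bbU\cap\bbB_\tau}\to\bigoplus_{\dim\tau=0}\Z_{\bbU\cap\bbB_\tau}\to\Z_\bbU\to0\]
of constant sheaves extended by zero is exact on stalks. Apply $R\Hom(-,\sO)$ and use that $\sO$ is acyclic on affinoids.
\end{proof}

\subsection{Changing the level}

\begin{theorem}\label{thm-exact}
Assume that $\WF(V)$ is nilpotent. There is an $e_0$ such that $\cS_\bullet^{(e)}(W)\to W$ is a resolution for all $e\ge e_0$ and all subquotients $W$ of $V$.
\end{theorem}

\begin{proof}
Fix $j\ge0$, write $L_x=L_x^{(j)}$, and let $\cF_n$ be the sheaf $\sigma\mapsto M(p^nL_\sigma)$ on $\BT$. Finitely many values of $j$ account for all levels. So it suffices to show that $M\to C^\bullet(\BT,\cF_n)$ is a quasi-isomorphism for $n\gg0$, with a bound which also works for subquotients.

\vskip4pt
{\it Step 1. A neighborhood of the diagonal.} For an integer $R\ge0$ put
\[\Delta_R=\{(x,y)\in\BT\times\BT:\ p^RL_y\subset\frg_{x,0}\}.\]
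By Lemma \ref{lem-convex} this is a $G$-stable subcomplex, and the fibers of both projections $\mathrm{pr}_1,\mathrm{pr}_2:\Delta_R\to\BT$ are finite convex subcomplexes. The projections are proper, $G$ has finitely many orbits on the cells, and $\Delta_R$ contains the diagonal.

Fix a facet $\sigma$ and a subalgebra $\frp$. Some $a\in G$ normalizes $\frp$ and is contracting on $\frg/\frp$. For $\tau=a^m\sigma$ with $m$ large we then have
\begin{equation}\label{eq-move}
L_\tau\subset p^2L_\sigma+\frp .
\end{equation}
This condition is open in $\frp$, so finitely many $\tau$ serve for all $\frp$. As $G$ has finitely many orbits of facets, we can fix $R$ such that for all $\sigma$ and $\frp$ there is a cell $\sigma\times\tau$ of $\Delta_R$ satisfying \eqref{eq-move}.

\vskip4pt
{\it Step 2. Comparing consecutive levels.} For $n\gg0$ let $\cG_n$ be the sheaf on $\Delta_R$ given by
\[\cG_n(\sigma\times\tau)=M\big(p^n(pL_\sigma+L_\tau)\big).\]
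There are natural maps $\cF_{n+1}\to R\mathrm{pr}_{1*}\cG_n$ and $\cF_n\to R\mathrm{pr}_{2*}\cG_n$. By proper base change, their stalks are maps as in Lemma \ref{lem-local}. For the first, take $J=pL_\sigma$; the hypothesis is \eqref{eq-move}. For the second, take $J=L_\tau$ and the family $(pL_\sigma)_\sigma$; the hypothesis holds with $\sigma=\tau$. By equivariance only finitely many stalks have to be considered. So for $n\gg0$, uniformly in subquotients, we obtain isomorphisms
\[H^*(\BT,\cF_{n+1})\xrightarrow{\ \alpha\ }H^*(\Delta_R,\cG_n)\xleftarrow{\ \beta\ }H^*(\BT,\cF_n).\]
The restriction of $\cG_n$ to the diagonal is $\cF_n$. Let $\rho:H^*(\Delta_R,\cG_n)\to H^*(\BT,\cF_n)$ be the resulting map. Then $\rho\beta=\mathrm{id}$, so $\rho$ is bijective. Hence the transition map $\rho\alpha:H^*(\BT,\cF_{n+1})\to H^*(\BT,\cF_n)$ is bijective for all $n\ge n_0$, say.

\vskip4pt
{\it Step 3. Passing to the limit.} Lemma \ref{lem-levels} gives an exact sequence of complexes
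\[0\to C^\bullet(\BT,M)\to\prod_{n\ge n_0}C^\bullet(\BT,\cF_n)\xrightarrow{1-\text{shift}}\prod_{n\ge n_0}C^\bullet(\BT,\cF_n)\to0,\]
where the first term has constant coefficients. By Step 2 it follows that $H^*(\BT,M)\cong H^*(\BT,\cF_n)$ for all $n\ge n_0$. Since $\BT$ is contractible, the left side is $M$ in degree zero.
\end{proof}

\begin{theorem}\label{thm-equiv}
The following are equivalent: {\rm(a)} $\cS^{(e)}_\bullet(V)\to V$ is a resolution for all large $e$; {\rm(b)} $V$ has a compact resolution; {\rm(c)} $\WF(V)$ is nilpotent. In particular, {\rm(a)} does not depend on $r$, and {\rm(c)} does not depend on $\Lambda$.
\end{theorem}

\begin{proof}
We noted (a)$\Rightarrow$(b) after Definition \ref{def-compact}. The other implications are Theorems \ref{thm-nilp} and \ref{thm-exact}.
\end{proof}

\begin{corollary}\label{cor-serre}
The admissible representations satisfying these conditions are stable under subquotients and extensions.
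\end{corollary}

\begin{proof}
This holds for condition (c), by \ref{WF-formal}.
\end{proof}

\section{Finiteness theorems}

\subsection{Ext groups}

\begin{theorem}\label{thm-ext}
Let $\WF(V)$ be nilpotent and let $W$ be admissible. Then $\Ext^i_G(V,W)$ and $\Ext^i_G(W,V)$ are finite-dimensional for all $i$. If $V$ and $W$ are locally $F$-analytic, then $\Ext^i_G(V,W)$ is also finite-dimensional when computed over the locally $F$-analytic distribution algebra.
\end{theorem}

\begin{proof}
Put $N=W'$. We begin with $\Ext^i_G(V,W)$. This part of the proof applies to both kinds of distribution algebras.

\vskip4pt
{\it Step 1. Diagrams.} The type-preserving elements form an open normal subgroup $G'$ of finite index in $G$. Since $\Ext_{D(G)}=(\Ext_{D(G')})^{G/G'}$, we may work with $G'$. A closed chamber is a strict fundamental domain for $G'$. Let $\sigma$ run through its faces, with stabilizers $P_\sigma\subset G'$. Put $L_\sigma=L_\sigma^{(e)}$ with $e\ge e_0$ large, and
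\[U_\sigma=\exp(pL_\sigma),\qquad R_\sigma=D_r(U_\sigma)\otimes_{D(U_\sigma)}D(P_\sigma).\]
The ring $R_\sigma$ is a crossed product of $D_r(U_\sigma)$ with the polycyclic-by-finite group $P_\sigma/U_\sigma$, so it is noetherian. It is flat over $D(P_\sigma)$.

A {\it diagram} is a family of $R_\sigma$-modules $\cF_\sigma$ with transitive $D(P_\tau)$-linear maps $\cF_\sigma\to\cF_\tau$ for $\sigma\subset\overline\tau$. Diagrams are the modules over a ring $\cR$, generated by the $R_\sigma$ and by symbols for these maps. The units $1_\sigma\in R_\sigma$ are orthogonal idempotents in $\cR$. We have a morphism of diagrams
\[\cF^1=(M(pL_\sigma))_\sigma\longrightarrow\cF^0=(M(L_\sigma))_\sigma .\]
Its components are compact maps of Banach spaces by Lemma \ref{lem-levels}, and each element of $\cR$ acts on both diagrams by bounded operators.

\vskip4pt
{\it Step 2. A compact quasi-isomorphism.} Let $Q_\bullet\to N$ be a projective resolution over $D(G')$. For $a=0,1$, Theorem \ref{thm-exact} resolves $M$ by sums of the modules $\Hom_{D(P_\sigma)}(D(G'),\cF^a_\sigma)$. So $\Ext^*_{D(G')}(N,M)$ is the cohomology of
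\[\mathrm{Tot}\bigoplus_\sigma\Hom_{D(P_\sigma)}(Q_\bullet,\cF_\sigma^a)=\Hom_\cR(\mathcal Q,\cF^a),\qquad\mathcal Q=\mathrm{Tot}\bigoplus_\sigma\cR1_\sigma\otimes_{D(P_\sigma)}Q_\bullet .\]
The complex $R_\sigma\otimes_{D(P_\sigma)}Q_\bullet$ is a projective resolution of the finitely generated $R_\sigma$-module $N(pL_\sigma)$. Hence it is homotopy equivalent to a complex of finitely generated free modules. Now $\mathcal Q$ is built from the base changes of these complexes by finitely many mapping cones. So it is homotopy equivalent to a complex $\mathcal Q'$ whose terms are finite sums of modules $\cR1_\sigma$.

Thus $\Hom_\cR(\mathcal Q',\cF^1)\to\Hom_\cR(\mathcal Q',\cF^0)$ is a quasi-isomorphism between complexes of Banach spaces, and it is compact in each degree. By the $p$-adic Schwartz lemma \cite[\S1]{Ki}, the cohomology is finite-dimensional.

\vskip4pt
{\it Step 3. The other variable.} By \cite[\S\S2, 4]{ST05} there is an anti-involution $\mathbb D$ of the bounded derived category of $D(G)$-modules with coadmissible cohomology. For any compact open $K$, the $D(K)$-module $H^j(\mathbb DM)$ is $\Ext^j_{D(K)}(M,D(K))$, made into a left module by inversion. By \cite[8.4]{ST03} and Proposition \ref{prop-flat},
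\[\Ext^j_{D(K_n)}(M,D(K_n))\otimes_{D(K_n)}\cA_n(\bbU)=\Ext^j_{\cA_n(\bbU)}\big(\cM_n(\bbU),\cA_n(\bbU)\big).\]
Since $\cN$ is stable under inversion, the representations dual to the $H^j(\mathbb DM)$ have nilpotent wave front set. Therefore $\Ext^i_{D(G)}(M,N)=\Hom(\mathbb DN,\mathbb DM[i])$ is finite-dimensional, by Step 2 applied to the cohomology modules.
\end{proof}

\subsection{Holonomic modules over completed enveloping algebras}

\begin{para}\label{setup-BB}
Let $\mathscr G$ be a split reductive group scheme over $\cO$, with Lie algebra $\mathfrak h$. Let $\theta$ be a character of the center of $U(\mathfrak h_E)$ which comes from a weight defined over $E$. Let $A^\circ$ be the $p$-adic completion of $U(p^m\mathfrak h)$, with $m\ge1$, and put $A=A^\circ[1/p]$. Then $A^\circ/\varpi=\Sym(\mathfrak h_{k_E})$. Let $\mathbf Y\subset\mathfrak h_{k_E}^*$ be the union of the subspaces $(\Lie B)^\perp$, for the finitely many Borel $k_E$-subgroups $B$ of $\mathscr G_{k_E}$.
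\end{para}

\begin{proposition}\label{prop-holonomic}
Let $m$ be sufficiently large in terms of $\theta$. Let $N$ be a finitely generated $A$-module with infinitesimal character $\theta$. Suppose that $N$ has a finitely generated $A^\circ$-lattice $N^\circ$ such that $N^\circ/\varpi$ is supported on $\mathbf Y$. Then $N$ has finite length.
\end{proposition}

\begin{proof}
Let $\Fl$ be the flag scheme of $\mathscr G$, of relative dimension $\nu$. Choose a dominant weight $\lambda$ which gives $\theta$. By \cite{BB}, the sheaf $\cD_\lambda$ of twisted differential operators on $\Fl_E$ has global sections $U(\mathfrak h_E)/(\ker\theta)$, and quasi-coherent $\cD_\lambda$-modules have no higher cohomology.

Let $\cD\subset\cD_\lambda$ be the sheaf of rings on $\Fl$ generated by $\sO_\Fl$ and $p^m\mathfrak h$, and let $\widehat\cD$ be its $p$-adic completion. We use as charts the Weyl group translates of the big cell. On a chart, an element of $\mathfrak h$ acts as an integral vector field plus a polynomial over $E$, and these vector fields span the tangent sheaf. So for large $m$, the sections of $\cD$ on a chart form the Weyl algebra generated over $\cO$ by $x_i$ and $p^m\partial/\partial x_i$, $1\le i\le\nu$. Moreover, $\cD/\varpi$ is the sheaf of functions on $T^*\Fl_{k_E}$, and the map to it from $A^\circ/\varpi$ is pullback along the moment map $\mu$.

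\vskip4pt
{\it Step 1. Localization.} We claim that $\widehat\cD[1/p]$ has global sections $A/(\ker\theta)$, and that $\Gamma(\Fl,-)$ is exact on coherent $\widehat\cD[1/p]$-modules. This is the theorem of \cite[\S\S5--6]{AW13}, see also \cite{St}. We recall the argument, to make clear that no hypothesis on $p$ is needed.

The groups $H^i(\Fl,\cD\otimes\sO(-j))$ are finitely generated over $U(p^m\mathfrak h)$. To see this, filter by order and use that $T^*\Fl\to\mathfrak h^*$ is projective. So their $p$-torsion is bounded, and the cohomology of $\widehat\cD\otimes\sO(-j)$ is obtained from them by completion. By \cite{BB}, this gives the assertion about global sections, and it shows that $H^i(\Fl,\widehat\cD\otimes\sO(-j))[1/p]=0$ for $i>0$.

Now let $\mathcal K$ be a coherent $\widehat\cD$-module without $p$-torsion. For $j\gg0$ the sheaf $\sO(j)\otimes\mathcal K/\varpi$ on $T^*\Fl_{k_E}$ is globally generated and has no $H^1$. Its sections lift, and exhibit $\mathcal K$ as a quotient of a finite sum of copies of $\widehat\cD\otimes\sO(-j)$. Descending induction on $i$ gives $H^i(\Fl,\mathcal K)[1/p]=0$ for $i>0$, which proves the claim.

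Put $\Loc(N)=\widehat\cD[1/p]\otimes_AN$. Using a finite presentation we get $\Gamma(\Fl,\Loc N)=N$. The same holds for any submodule $N_1\subset N$. By exactness, $N_1$ is the space of global sections of the image of $\Loc N_1$ in $\Loc N$. So it suffices to show that the sections of $\Loc N$ on each chart form a module of finite length.

\vskip4pt
{\it Step 2. Holonomicity.} Let $\mathcal K$ be the image of $\widehat\cD\otimes N^\circ$ in $\Loc N$. Then $\mathcal K/\varpi$ is supported on $\mu^{-1}(\mathbf Y)$. The set $\mu^{-1}((\Lie B)^\perp)$ is the union of the conormal bundles to the Bruhat cells of $B$, because $\Lie B$ surjects onto the tangent spaces of these cells. So the support has dimension at most $\nu$.

On a chart, consider a strictly increasing chain of submodules of $\Loc N$. Intersecting with $\mathcal K$ and reducing modulo $\varpi$, we obtain a chain in $\mathcal K/\varpi$. Its successive quotients are reductions of lattices in nonzero finitely generated modules over the completed Weyl algebra. Bernstein's inequality \cite[Theorem B]{AW13} says that such a reduction has support of dimension at least $\nu$. Hence the length of the chain is at most the sum of the multiplicities of $\mathcal K/\varpi$ along the $\nu$-dimensional components of its support.
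\end{proof}

\subsection{Finite length}

\begin{theorem}\label{thm-length}
If $\WF(V)$ is nilpotent, then $V$ has finite length.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-ext} the algebra $\mathrm{End}_G(V)$ is finite-dimensional. So the center of $U(\frg_E)$ acts through a finite-dimensional quotient. We may enlarge $E$ and pass to the steps of a finite filtration of $V$. Thus we may assume that $M$ has an infinitesimal character $\theta$ as in \ref{setup-BB}, and that $(\mathrm{Res}_{F/\Qp}\mathbf G)_E$ is the generic fiber of a split reductive group scheme $\mathscr G$.

Choose $a$ such that $\mathcal L=p^{-a}\Lie\mathscr G$ contains $p^{-2}\Lambda$, and put
\[\bbU=\{\chi:\ \|\chi\|_\Lambda\le p^{-2}\text{ and }|\ell_Y(\chi)|\le1\text{ for all }Y\in\mathcal L\}.\]
Then $\sO(\bbU)$ is the Tate algebra in the $\ell_Y$, with $Y$ running through a basis of $\mathcal L$. The homomorphism $D(K_n)\to\cA_n(\bbU)$ sends $p^nY$ to $\ell_Y$. Reducing modulo $\varpi$, we see that $\cA_n(\bbU)^\circ$ is the algebra $A^\circ$ of \ref{setup-BB}, with $m=n-a$. Put $N=\cM_n(\bbU)$.

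\vskip4pt
{\it Step 1. For $n\gg0$ the module $N$ has finite length.} Each $\frp_E$ contains a Borel subalgebra defined over $E$, and this extends to a Borel subgroup scheme of $\mathscr G$. So the points of $\cN\cap\bbU$ reduce to points of $\mathbf Y$. Lift a finite set of generators of the ideal of $\mathbf Y$ to polynomials $f\in\sO(\bbU)^\circ$. The domains $\bbU\cap\{|f|\ge1\}$ do not meet $\cN$, so $\cM_n$ vanishes on them for $n\gg0$. By \ref{Mn}(3), each $f$ acts nilpotently on $N^\circ/\varpi$, for any finitely generated lattice $N^\circ$. Now Proposition \ref{prop-holonomic} applies.

\vskip4pt
{\it Step 2. For $n\gg0$ no nonzero subquotient is lost.} Let $M_1$ be the dual of a nonzero subquotient of $V$. By Theorem \ref{thm-exact}, we have $M_1(L_v^{(e_0)})\ne0$ for one of the vertices $v$ of a fixed chamber. Let $\bbB\subset\bbU$ be a polydisc, of radius $s'$. For $n\gg0$, independently of $M_1$, every $h\in K_n$ lies in $U_v^{(e_0)}$ and satisfies $\|h-1\|\le s'$ in $D_r(U_v^{(e_0)})$. By \ref{prop-star}(3), the homomorphism $D(K_n)\to D_r(U_v^{(e_0)})$ then extends to $\cA_n(\bbB)$. So the nonzero map $M_1\to M_1(L_v^{(e_0)})$ factors through $\cA_n(\bbU)\otimes_{D(K_n)}M_1$, and this module is nonzero.

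\vskip4pt
Fix an $n$ for which both steps hold. The functor $\cA_n(\bbU)\otimes_{D(K_n)}-$ is exact, so the length of $V$ is at most that of $N$.
\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Parabolic induction}

\begin{theorem}\label{thm-induction}
Let $Q\subset G$ be a parabolic subgroup with Levi factor $G_1$. Let $\pi$ be an admissible representation of $G_1$ with nilpotent wave front set. Then $V=\Ind_Q^G\pi$ has nilpotent wave front set.
\end{theorem}

\begin{proof}
The representation $V$ is admissible by \cite[2.1.2]{Em}. Write $\Lie Q=\frg_1\oplus\frn$. Let $x$ be a special vertex in the apartment of a maximal split torus of $G_1$. Let $K$ be the maximal compact subgroup of its stabilizer, so that $G=KQ$. Take $\Lambda=\frg_{x,0}$ and $\Lambda_1=\Lambda\cap\frg_1$. Then $\Lambda$ is $K$-stable, and $\Lambda\cap\Lie Q=\Lambda_1\oplus(\Lambda\cap\frn)$. Evaluation at $1$ dualizes to a $D(Q)$-linear map $\pi'\to M$.

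Let $\bbU$ be a Laurent domain disjoint from $\cN$. We claim that $\pi'$ maps to zero in $\cM_n(\bbU)$ for $n\gg0$. By \ref{Mn}(2) we may replace $\bbU$ by a neighborhood of a point $\chi\notin\cN$. There are two cases.

Suppose that $\chi(X)\ne1$ for some $X\in\Lambda\cap\frn$. Shrink $\bbU$ so that $\delta_X-1$ is a unit on it. Then $\exp(p^nX)-1$ is invertible in $\cA_n(\bbU)$ for $n\gg0$. As it kills $\pi'$, the claim follows.

Suppose instead that $\chi$ is trivial on $\Lambda\cap\frn$. If $\frp_1$ is a minimal parabolic subalgebra of $\frg_1$, then $\frp_1\oplus\frn$ is one of $\frg$, so $\chi$ is nontrivial on $\Lambda_1\cap\frp_1$. Hence $\chi|_{\Lambda_1}\notin\WF(\pi)$. Shrink $\bbU$ so that it maps into a Laurent domain $\bbU_1\subset\bbX_{\Lambda_1}$ disjoint from $\WF(\pi)$. By \ref{functoriality}, the map $\pi'\to\cM_n(\bbU)$ factors through $\cA_n(\bbU_1)\otimes_{D(\exp p^n\Lambda_1)}\pi'$, which is zero for $n\gg0$. This proves the claim.

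The group $K$ acts on $\bbX$ preserving $\cN$, and $\bbU$ has only finitely many translates. Each $k\in K$ induces an isomorphism $\cM_n(k^{-1}\bbU)\cong\cM_n(\bbU)$. So for $n\gg0$ all the spaces $k\pi'$ map to zero in $\cM_n(\bbU)$. They span a dense subspace of $M$, because a function in $V$ which vanishes on $K$ is zero. Hence $\cM_n(\bbU)=0$.
\end{proof}

\begin{corollary}
Let $W$ be a finite-dimensional locally analytic representation of $G_1$, and let $\pi$ be a smooth representation of $G_1$ of finite length. Then every subquotient of $\Ind_Q^G(W\otimes\pi)$ has nilpotent wave front set. The same is true for the Orlik-Strauch representations of \cite{OS} attached to smooth representations of finite length.
\end{corollary}

\begin{proof}
By \cite[II.3.1]{SS}, $\pi$ has a resolution by finite sums of representations compactly induced from finite-dimensional representations of stabilizers of facets. Tensoring it with $W$ gives a compact resolution of $W\otimes\pi$. Now apply Theorems \ref{thm-nilp} and \ref{thm-induction} and Corollary \ref{cor-serre}. An Orlik-Strauch representation is by construction a closed subrepresentation of a successive extension of such induced representations.
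\end{proof}

\subsection{The $p$-adic Langlands correspondence for $\GL_2(\Qp)$}

\begin{theorem}
Let $\Pi$ be an absolutely irreducible admissible unitary Banach space representation of $\GL_2(\Qp)$. Then its space of locally analytic vectors has nilpotent wave front set.
\end{theorem}

\begin{proof}
The representation $\Pi$ has a central character \cite{DS}, and each $\Pi^\circ/p^k$ has finite length \cite{CDP}. So $\Pi^\circ/p^k$ has a standard presentation \cite[III.1.1]{Co}. This means that it is the $H_0$ of an equivariant coefficient system of finite submodules of $\Pi^\circ/p^k$ on the tree, in which the module on an edge is the intersection of the modules on its vertices. The transition maps are injective, so $H_1$ vanishes. The chain complex is therefore a resolution as in Theorem \ref{thm-banach}.
\end{proof}

By Theorem \ref{thm-induction}, the conclusions of Theorem B also hold for the representations of $\GL_n(\Qp)$ which are parabolically induced from one such representation and characters.

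\begin{remark}
The condition of Theorem \ref{thm-equiv} is a real restriction. If $G$ is compact modulo its center, then $\BT$ is a point, and (a) says that $M=M(pL)=M(L)$ for a suitable $L$. By Lemma \ref{lem-levels} this forces $V$ to be finite-dimensional. For any $G$ of positive dimension and any cocompact discrete subgroup $\Gamma$, the admissible representation $C^{\rm la}(\Gamma\backslash G,E)$ has wave front set $\bbX$, because its dual is free over $D(K_n)$ for large $n$. So it has no compact resolution.
\end{remark}

\end{document}
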